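\documentclass[11pt,letterpaper]{amsart}
\usepackage{geometry,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{subsection}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{fact}[thm]{Fact}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathbb W}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\ff}{\mathfrak f}
\newcommand{\ee}{\mathfrak e}
\newcommand{\tu}{\tilde u}
\newcommand{\ii}{\mathbf i}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\supp}{supp}

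\begin{document}

\title{Log-gas bridges with arbitrary endpoints via loop equations and the Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ particles that follow $\beta$-Dyson Brownian motion and are conditioned to begin and end at prescribed positions. For every $\beta\ge2$, and all bounded boundary data whose empirical measures converge, we show that the centered height function converges to the Gaussian free field on the liquid region, in the complex structure predicted by Kenyon and Okounkov. Nothing is assumed about the limit shape. As an application we obtain a central limit theorem for the Harish-Chandra--Itzykson--Zuber measure at every real coupling.

The proof combines loop equations that involve both ends of the bridge with a self-improving Lipschitz estimate for its drift. It uses no determinantal formulas.
\end{abstract}
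\maketitle
\tableofcontents

\section{Introduction}

\subsection{Preface}
A log-gas at inverse temperature $\beta=2\theta$ is a measure on $\W=\{x_1>\dots>x_N\}$ whose density contains the factor $\Delta(x)^{\beta}$, where $\Delta(x)=\prod_{i<j}(x_i-x_j)$. Its natural time evolution is {\em Dyson Brownian motion}
\begin{equation}\label{DBM}
dx_i=\frac{dB_i}{\sqrt N}+r_i(x)\,dt,\qquad r_i(x)=\frac{\theta}{N}\sum_{j\ne i}\frac1{x_i-x_j}.
\end{equation}
In this paper we start (\ref{DBM}) from $x(0)=a$ and condition on $x(1)=b$. We call the result the {\em Dyson bridge}, and view it as a random surface through its {\em height function}
$$h_N(t,x)=\#\{i: x_i(t)>x\}.$$
When $\theta=1$ the curves are non-intersecting Brownian bridges, the diffusive version of the paths that encode a lozenge tiling. Other values of $\theta$ play the same role for tilings with Jack, Macdonald and Koornwinder weights.

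\subsubsection{Log-gases and the Gaussian free field}
Loop equations yield Gaussian fluctuations for log-gases on the line \cite{J}, on shifted integer lattices \cite{BGG} and on shifted quadratic lattices \cite{DK}. In each case the one-cut covariance is that of a section of the Gaussian free field (GFF). Dimitrov and Knizel conjectured in \cite{DK} that the full field governs $q$-Racah tilings of a hexagon, and this was proved in \cite{GoH,DDL}. Their conjecture is an instance of the prediction of Kenyon and Okounkov \cite{KO}: for {\em any} boundary condition the height should fluctuate as a GFF, in a complex structure that is read off from the limit shape.

The prediction has been confirmed in two directions. For the determinantal case $\theta=1$ it is known for uniform tilings of trapezoids \cite{P}, of gluings of trapezoids \cite{BoGG}, and of polygons with a connected liquid region \cite{H2}. For general $\theta$, Gaussian fields have been found in Dyson Brownian motion \cite{Sp,Is}, in corners processes \cite{BG}, and in the Markov chains covered by the dynamical loop equation \cite{GoH}. In these general $\theta$ results arbitrary data can be prescribed on one side at most, so that the transition probabilities are explicit.

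Once both sides are prescribed, the transition probabilities involve multivariate Bessel functions, or skew Jack polynomials on a lattice. Their leading order asymptotics, and hence the limit shape, are known \cite{GZ,Gu04,GH1,GH2,HM}. For $\theta=1$ edge statistics were studied in \cite{H1}. To our knowledge the global fluctuations were not known for general boundary data at any value of $\theta$. We determine them for all $\theta\ge1$.

\subsubsection{Spherical integrals}
Let $\mathbf A,\mathbf B$ be the diagonal matrices with entries $a,b$. The {\em Harish-Chandra--Itzykson--Zuber (HCIZ) measure} is the probability measure on $U(N)$ proportional to
\begin{equation}\label{HCIZ}
\exp\big(N\tr(\mathbf A\mathbf U\mathbf B\mathbf U^*)\big)\,d\mathbf U .
\end{equation}
Let $\mathbf U$ have this law, and let $\mathbf G$ be an independent GUE matrix with entries of variance $1/N$. Then the eigenvalues of
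\begin{equation}\label{Xt}
\mathbf X_t=\mathbf D_t+\sqrt{t(1-t)}\,\mathbf G,\qquad \mathbf D_t=(1-t)\mathbf A+t\,\mathbf U\mathbf B\mathbf U^*,
\end{equation}
are distributed as the $\theta=1$ bridge at time $t$, see \cite{Gu04}. The quaternionic analogue gives $\theta=2$. The leading asymptotics of (\ref{HCIZ}) were predicted in \cite{Ma} and proved in \cite{GZ}. The finer results that we know of, such as \cite{GN}, are perturbative and need $\|\mathbf A\|\|\mathbf B\|$ to be small. Our theorem has no such restriction.

\subsection{Main results}
We make one assumption throughout.

\medskip\noindent{\bf Assumption 1.} The number $\theta\ge1$ is fixed. The points $a=a^N$ and $b=b^N$ lie in $\W\cap[-R,R]^N$ for a fixed $R$, and their empirical measures converge weakly.

\medskip
Under this assumption $\mu_N(t)=N^{-1}\sum_i\delta_{x_i(t)}$ converges to a continuous density $\rho(t,x)$, see Proposition \ref{LLN}. The {\em liquid region} is the open set $\D=\{\rho>0\}\subset(0,1)\times\R$. On $\D$ there is a velocity field $V$ such that the {\em complex slope} $\ff=V+\ii\pi\theta\rho$ is smooth and
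\begin{equation}\label{Burgers}
\ff_t+\ff\,\ff_x=0 .
\end{equation}
The Kenyon--Okounkov complex structure on $\D$ is the one whose holomorphic functions are the solutions of $\varphi_t+\ff\varphi_x=0$. Its Laplacian is
$$\mathcal L\varphi=\partial_t\Big(\frac{\varphi_t+V\varphi_x}{\pi\theta\rho}\Big)+\partial_x\Big(\frac{V\varphi_t+|\ff|^2\varphi_x}{\pi\theta\rho}\Big).$$
Let $\mathsf G$ be the Dirichlet Green function of $-\mathcal L$ on $\D$, extended by zero. It is defined as the increasing limit of the Green functions of an exhaustion of $\D$. The GFF on $\D$ is the centered Gaussian field with covariance $\mathsf G$.

\begin{thm}\label{Main}
Suppose that Assumption 1 holds. Let $\kappa$ be a finite measure with compact support in $(0,1)$. Let $\phi(t,x)$ be measurable, continuous in $x$, and bounded by a polynomial in $x$. Then
\begin{equation}\label{pairing}
\sqrt{\pi\theta}\iint\big(h_N(t,x)-\E h_N(t,x)\big)\phi(t,x)\,dx\,\kappa(dt)
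\end{equation}
converges in distribution to a centered Gaussian variable with variance
$$\iiiint \mathsf G(s,y;t,x)\,\phi(s,y)\phi(t,x)\,dy\,dx\,\kappa(ds)\kappa(dt).$$
The variance of (\ref{pairing}) converges too, and so do all of its moments if $\phi$ is bounded.
\end{thm}

Linear combinations of the variables (\ref{pairing}) are of the same form, so the convergence is joint. The choice $\kappa=\delta_t$, $\phi=f'$ gives the linear statistic $\sum_i f(x_i(t))$.

\begin{cor}\label{CorHCIZ}
Let $a,b$ be as in Assumption 1 and let $\mathbf U$ have the law (\ref{HCIZ}). For every $t\in(0,1)$ and every real polynomial $p$, the variable $\tr p(\mathbf D_t)-\E\tr p(\mathbf D_t)$ converges in distribution to a centered Gaussian.
\end{cor}

\begin{rem}
The limits of the boundary data may have atoms, gaps or singular parts. The points $a,b$ may have outliers, and no rate of convergence is needed. The arctic boundary may have cusps, tacnodes or worse singularities. In particular, there is no off-criticality condition of the kind imposed in \cite{BGG,DK,BoGG}.
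\end{rem}

\begin{rem}
We do not treat $\beta<2$, where the convexity behind Lemma \ref{Struct}(b) fails. Nor do we treat lattice models with $\theta\ne1$ and two-sided boundary data.
\end{rem}

Here is the idea of the proof. The bridge is (\ref{DBM}) with an extra drift $u$, and its time reversal has an extra drift $\tu$. Neither drift is explicit. We show that the second time derivative of a linear statistic obeys an exact loop equation, in which every singular term cancels and the only unclosed term is $\sum_i g'(x_i)u_i\tu_i$. We then prove that in the liquid region $u_i$ and $\tu_i$ are Lipschitz functions of $x_i$, up to an error $N^{-3/5}$. This is enough to linearize the product. The covariance of $h_N$ then solves $\mathcal L$ in the limit, and a maximum principle forces it to vanish on $\partial\D$.

Several tools are borrowed. The covariance formula of Section \ref{S3} is a Clark--Ocone version of the Helffer--Sj\"ostrand representation \cite{HS,NS}. Lemma \ref{ExpLoop} uses transport as in \cite{BLS}. The cancellation (\ref{cancel}) is used in \cite{Bou}, and (\ref{Menger}) is akin to the curvature identity of \cite{MV}. The two-point maximum principle of Section \ref{S6.2} is modelled on \cite{KNV}.

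\subsection*{Outline}
Section \ref{S2} defines the model and recalls its law of large numbers. Section \ref{S3} represents covariances through a tangent process, and Section \ref{S4} derives the loop equations. Section \ref{S5} proves Theorem \ref{Main} assuming Fact \ref{Fact}, which is established in Section \ref{S6}. Corollary \ref{CorHCIZ} is proved in Section \ref{S7}.

\section{General setup}\label{S2}

We write $\la\cdot,\cdot\ra$ and $|\cdot|$ for the Euclidean product and norm. For a vector $\xi$ we put $\xi_{ij}=\xi_i-\xi_j$. For a function $g$ on $\R$, the vector with entries $g(x_i)$ is denoted by $g(x)$, and $g[x,y]$, $g[x,y,z]$ are divided differences. We set $\HH\rho(x)=\mathrm{p.v.}\int\rho(y)(x-y)^{-1}dy$. Constants $c,C$ do not depend on $N$ and are uniform for $t$ in compact subsets of $(0,1)$. Constants $C_N$ may depend on $N$.

\subsection{Definition of the system}
By \cite{R1,R2}, the process (\ref{DBM}) has transition density
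$$p_t(x,y)=C_{N,t}\,\Delta(y)^{2\theta}e^{-N(|x|^2+|y|^2)/2t}\,\mathcal B(Nx/t,y),\qquad \mathcal B(x,y)=\mathcal B(y,x)=\int e^{\la x,z\ra}\nu_y(dz).$$
Here $\nu_y$ is a permutation invariant probability measure on the convex hull of the permutations of $y$. Put
$$\Psi(t,x)=p_{1-t}(x,b),\quad \tilde\Psi(t,x)=p_t(x,a),\quad u=N^{-1}\nabla\log\Psi,\quad \tu=N^{-1}\nabla\log\tilde\Psi .$$
The Dyson bridge is the Doob transform of (\ref{DBM}) by $\Psi$. It stays in $\W$ and solves
\begin{equation}\label{SDE}
dx=N^{-1/2}dB+(r+u)\,dt .
\end{equation}
At time $t$ its density is proportional to $\Delta^{2\theta}\Psi\tilde\Psi$. Its time reversal is the bridge from $b$ to $a$, so every statement about $u$ has a counterpart for $\tu$.

Let $\G=\partial_t+\frac1{2N}\sum_i\partial_i^2+(r+u)\cdot\nabla$ be the generator of (\ref{SDE}). We use the symmetric matrices
$$A=-\nabla r,\qquad Q=\nabla u,\qquad Q^\circ=Q+(1-t)^{-1},\qquad K=A-Q .$$
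Explicitly, $(A\xi)_i=\frac\theta N\sum_{j\neq i}\xi_{ij}/x_{ij}^2$. We also use the convex function
$$\mathcal W(x)=\theta(\theta-1)N^{-2}\sum_{i<j}x_{ij}^{-2}.$$
By a {\em graph Laplacian} we mean a symmetric matrix with non-positive off-diagonal entries and zero row sums.

\begin{lem}\label{Alg}
For $x\in\W$, $\xi\in\R^N$ and smooth $g$ we have
\begin{gather}
(Ag(x))_i=g'(x_i)r_i-\frac\theta N\sum_{j\ne i}g[x_i,x_i,x_j],\label{cancel}\\
2\la g(x),r\ra=\theta N\iint g[y,z]\,d\mu_N d\mu_N-\theta\int g'd\mu_N,\label{symm}\\
|A\xi|^2\ge\frac{2\theta^2}{N^2}\sum_{i<j}\frac{\xi_{ij}^2}{x_{ij}^4},\qquad Ax=r,\qquad |r|^2=\frac{2\theta^2}{N^2}\sum_{i<j}\frac1{x_{ij}^2}=\frac{\theta}{N}\tr A.\label{Menger}
\end{gather}
\end{lem}
\begin{proof}
The first two identities and $Ax=r$ are immediate. Expand $|A\xi|^2$. The diagonal terms give the right side of the inequality. A triple $\{i,j,k\}$ contributes $2\theta^2N^{-2}$ times the cyclic sum of $\xi_{ij}\xi_{ik}x_{ij}^{-2}x_{ik}^{-2}$.

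Interpolate $\xi$ at $x_i,x_j,x_k$ by $\alpha x^2+\gamma x+\mathrm{const}$, so that $\xi_{ij}/x_{ij}=\alpha(x_i+x_j)+\gamma$. Then $\xi_{ij}\xi_{ik}/(x_{ij}x_{ik})=P(x_i)$, where $P$ is a quadratic with leading coefficient $\alpha^2$ whose coefficients are symmetric in the triple. The cyclic sum is therefore $P[x_i,x_j,x_k]=\alpha^2\ge0$. It vanishes for $\xi=x$, which gives the formula for $|r|^2$.
\end{proof}

\begin{lem}\label{Struct}
The following hold for $t<1$.
\begin{enumerate}
\item[(a)] The entries of $(1-t)u+x$ lie in $[-R,R]$ and are ordered as those of $x$. Moreover, $0\le Q^\circ\le CN^2$ and $|u_{ij}|\le CN^2|x_{ij}|$.
\item[(b)] The matrix $A-Q^\circ$ is a graph Laplacian. In particular, $0\le Q^\circ\le A$.
\item[(c)] Define $Z$ by $\la\xi,Z\xi\ra=-\frac{2\theta}N\sum_{i<j}u_{ij}\xi_{ij}^2x_{ij}^{-3}$. Then
$$\G u=Au,\qquad \G K=K^2-\Hess\mathcal W,\qquad \G A=A^2-\Hess\mathcal W+Z .$$
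\end{enumerate}
\end{lem}
\begin{proof}
(a) The vector $(1-t)u+x$ is the mean of an exponential tilt of $\nu_b$, and $Q^\circ$ is $N(1-t)^{-2}$ times the covariance of this tilt. The ordering holds because $\log\mathcal B(\cdot,b)$ is convex and symmetric. For the last bound compare $u$ at $x$ and at the point with $x_i,x_j$ exchanged.

(c) The function $\Psi$ solves the backward equation of (\ref{DBM}). Differentiating the resulting equation for $\log\Psi$ gives $\G u=Au$. By (\ref{Menger}), the backward equation is equivalent to
\begin{equation}\label{FK}
\partial_t\Phi+\tfrac1{2N}\textstyle\sum_i\partial_i^2\Phi=N\mathcal W\Phi,\qquad\Phi=\Delta^\theta\Psi .
\end{equation}
We have $K=-N^{-1}\Hess\log\Phi$, and two differentiations give the formula for $\G K$. The same computation with $\Psi\equiv1$ gives $\G A$ in the absence of $u$. Finally, $Z=(u\cdot\nabla)A$.

(b) The row sums vanish because $\sum_i z_i$ is constant on the support of $\nu_b$. By Girsanov's theorem, $\Phi$ is a constant multiple of the Feynman--Kac kernel of (\ref{FK}) with killing on $\partial\W$. This kernel is the pointwise limit of its time discretizations.

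Each discretized integrand is a product of factors $e^{-\omega(y-y')}$, where $y,y'$ are two scalar variables and $\omega$ is convex with values in $(-\infty,\infty]$. Here we use $\theta\ge1$. Such products are log-supermodular, and this property survives integrating out variables \cite{KR}. Hence $\partial_i\partial_j\log\Phi\ge0$ for $i\ne j$.
\end{proof}

\subsection{Law of large numbers and a priori bounds}
We use the following known result.

\begin{prop}\label{LLN}
Under Assumption 1 there is a continuous function $\rho\ge0$ on $(0,1)\times\R$ such that $\mu_N(t)\to\rho(t,x)dx$ weakly in probability for each $t$. It has bounded support and satisfies $\rho\le C_\theta(t(1-t))^{-1/2}$. There is a function $V$ on $\D=\{\rho>0\}$ such that $\ff=V+\ii\pi\theta\rho$ is smooth on $\D$ and satisfies (\ref{Burgers}).
\end{prop}

For $\theta=1$ this is due to \cite{GZ,Gu04}; the regularity statements are collected in \cite{AH}. The bound and the continuity follow from \cite{Bi}, because $\rho(t,\cdot)$ is a free convolution with a semicircle law of variance $\theta t(1-t)$. For general $\theta$ the large deviation principle for (\ref{DBM}), and the limit of $N^{-2}\log\mathcal B$, are given in \cite{GH1,HM}. After dilating space by $\sqrt\theta$, the rate function is $\theta$ times the one for $\theta=1$. The limit shapes therefore agree up to this dilation.

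Integration by parts against the density $\Delta^{2\theta}\Psi\tilde\Psi$ gives the {\em static loop equation}
\begin{equation}\label{static}
\E\big[\la\varphi,2r+u+\tu\ra+N^{-1}\operatorname{div}\varphi\big]=0 .
\end{equation}
It holds for smooth vector fields $\varphi$ of polynomial growth. It also holds for $\varphi=r$, since $2\theta>1$.

\begin{lem}\label{Apriori}
For $t\in(0,1)$ we have $\E\big[|x|^2+|r|^2+|u|^2+|\tu|^2\big]\le CN$. There is $R'$ with $\PP(\max_i|x_i(t)|>R')\to0$, and all moments of $\max_i|x_i(t)|$ are bounded in $N$.
\end{lem}
\begin{proof}
Let $y$ be the bridge from $0$ to $0$, driven by the same $B$. Its extra drift is $-y/(1-t)$, and $y(t)$ is a Gaussian $\beta$-ensemble of bounded width. If $x_i-y_i$ is maximal over $i$, then $r_i(x)\le r_i(y)$. With Lemma \ref{Struct}(a) this gives $x_i\le y_i+R$ for all $i$, and similarly $x_i\ge y_i-R$. The claims about $x,u,\tu$ follow. Taking $\varphi=r$ in (\ref{static}) and using (\ref{Menger}) gives $(2-\theta^{-1})\E|r|^2=-\E\la r,u+\tu\ra$, which bounds $\E|r|^2$.
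\end{proof}

By (\ref{SDE}) and the lemma, $N^{-1}\E|x(t)-x(t')|^2\le C|t-t'|$. Hence the convergence in Proposition \ref{LLN} is locally uniform in $t$.

\section{The tangent process}\label{S3}

\subsection{Representation of covariances}
Let $J(t,s)$ be the Jacobian of the flow of (\ref{SDE}) from time $t$ to time $s$, so that $\partial_sJ=-KJ$. By Lemma \ref{Struct}(b), the entries of $J(t,s)$ are non-negative, and all of its row and column sums equal $(1-s)/(1-t)$.

Let $O$ be a $C^1$ function with bounded gradient. For $t<s$, the gradient of $\E[O(x(s))\mid x(t)=x]$ is $\E[J(t,s)^T\nabla O(x(s))\mid x(t)=x]$. This conditional expectation solves the backward equation, so It\^o's formula gives
\begin{equation}\label{CO}
O(x(s))-\E O(x(s))=\frac1{\sqrt N}\int_0^s\la v^O(t),dB\ra,\qquad v^O(t)=\E\big[J(t,s)^T\nabla O(x(s))\mid\mathcal F_t\big].
\end{equation}
Now take $F=\sum_if(x_i(s))$, write $v$ for the corresponding process, and set $v=0$ after time $s$. Then $|v_i(t)|\le\|f'\|_\infty(1-s)/(1-t)$. Since $J$ also contracts the Euclidean norm, we get
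\begin{equation}\label{conc}
\Var F\le\E\int (f')^2d\mu_N(s),\qquad \PP\big(|F-\E F|>N\lambda\big)\le2e^{-N^2\lambda^2/2\|f'\|_\infty^2}.
\end{equation}
The first bound extends to $f'$ of polynomial growth by truncation.

\begin{prop}\label{Tangent}
Let $f'$ be bounded and continuous, and define the {\em tangent process} by $\dot\eta=-K\eta+v$, $\eta(0)=0$. Then $|\eta_i(t)|\le\|f'\|_\infty t(1-t)$. For every $t\in(0,1)$ and every $O$ as above,
\begin{equation}\label{cov}
\Cov\big(F,O(x(t))\big)=N^{-1}\E\la\nabla O(x(t)),\eta(t)\ra .
\end{equation}
In addition,
\begin{equation}\label{energy}
\E\int_0^1\big(|\dot\eta|^2+\la\eta,\Hess\mathcal W\,\eta\ra\big)dt\le N\|f'\|_\infty^2 .
\end{equation}
\end{prop}
\begin{proof}
We have $\eta(t)=\int_0^tJ(t',t)v(t')dt'$. This gives $|\eta_i(t)|\le\|f'\|_\infty(t\wedge s)(1-t\vee s)$, and together with (\ref{CO}) it gives (\ref{cov}).

By Lemma \ref{Struct}(c), the drift of $\la\eta,K\eta\ra$ is
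$$|K\eta|^2-\la\eta,\Hess\mathcal W\,\eta\ra+2\la K\eta,\dot\eta\ra=|v|^2-|\dot\eta|^2-\la\eta,\Hess\mathcal W\,\eta\ra .$$
The process $\la\eta,K\eta\ra$ is non-negative and starts from $0$. Stop it when $(t,x)$ leaves a compact subset of $[0,1)\times\W$ and take expectations. Letting the compact set grow gives (\ref{energy}).
\end{proof}

\section{Loop equations}\label{S4}

\subsection{Formulation}\label{S4.1}
Fix $s\in(0,1)$ and $f$ with $f'\in C_c^\infty(\R)$, and let $F=\sum_if(x_i(s))$. Let $\PP_\lambda$ be the law of the bridge reweighted by $e^{\lambda F}$.

Under $\PP_\lambda$ the process has the same structure as before. For $t<s$ the function $\Psi$ is multiplied by $\E[e^{\lambda F}\mid x(t)=x]$, and for $t>s$ the function $\tilde\Psi$ is multiplied by it. Inside $\E_\lambda$, the letters $u,\tu$ denote the correspondingly modified drifts. By the formula for $p_t$, for $t\neq s$ they are smooth on $\R^N$ with derivatives of polynomial growth. Equation (\ref{static}) and the identity $\G u=Au$ remain valid.

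By a {\em regular functional} we mean a finite sum of expressions $\int k\,d\mu^{\otimes m}$, where $k$ is smooth and its derivatives are bounded uniformly in $N$. The letter $S$ denotes regular functionals, which may change from line to line. For $g\in C_c^\infty(\R)$ we single out
$$T_g(\mu)=\frac12\iint\omega_\mu[x,y]\,\mu(dx)\mu(dy),\qquad\omega_\mu(x)=\int g[x,x,z]\,\mu(dz).$$

\begin{prop}\label{Loop}
Let $g\in C_c^\infty(\R)$, let $\hat g$ be a primitive of $g$, and let $t\ne s$. Then
\begin{align}
\E_\lambda\sum_ig(x_i)(u_i+\tu_i)&=-\theta N\,\E_\lambda\iint g[x,y]\,d\mu_Nd\mu_N+\E_\lambda S(\mu_N),\label{L1}\\
\partial_t\,\E_\lambda\sum_i\hat g(x_i)&=\E_\lambda\sum_ig(x_i)\frac{u_i-\tu_i}2,\label{L2}\\
\partial_t\,\E_\lambda\sum_ig(x_i)\frac{u_i-\tu_i}2&=-\E_\lambda\sum_ig'(x_i)u_i\tu_i+\theta^2N\,\E_\lambda T_g(\mu_N)+\E_\lambda S(\mu_N).\label{L3}
\end{align}
At $t=s$ the right side of (\ref{L2}) jumps by $-\lambda\,\E_\lambda\int gf'\,d\mu_N(s)$.
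\end{prop}
\begin{proof}
Equation (\ref{L1}) follows from (\ref{static}) and (\ref{symm}). Equation (\ref{L2}) follows from It\^o's formula and (\ref{static}).

By $\G u=Au$, the drift of $\sum_ig(x_i)u_i$ is
$$\sum_i\Big[g'(x_i)(r_i+u_i)u_i+\frac{g''(x_i)u_i}{2N}+\frac{g'(x_i)Q_{ii}}N\Big]+\la Ag(x),u\ra .$$
Insert (\ref{cancel}), and subtract (\ref{static}) for the field $\varphi_i=g'(x_i)u_i$. All terms containing $r$ or $Q$ cancel, and we obtain
$$\partial_t\E_\lambda\sum_ig(x_i)u_i=-\E_\lambda\Big[\sum_ig'(x_i)u_i\tu_i+\la\omega,u\ra\Big],\qquad\omega=\theta\omega_{\mu_N}(x)+\frac{1-\theta}{2N}g''(x).$$
Time reversal gives the same formula for $-\partial_t\E_\lambda\sum_ig(x_i)\tu_i$, with $\la\omega,\tu\ra$ in the last term. Average the two formulas. By (\ref{static}) and (\ref{symm}),
$$-\tfrac12\E_\lambda\la\omega,u+\tu\ra=\E_\lambda\big[\la\omega,r\ra+\tfrac1{2N}\operatorname{div}\omega\big]=\E_\lambda\big[\theta^2NT_g(\mu_N)+S(\mu_N)\big].$$
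This proves (\ref{L3}).

As $t$ crosses $s$, the drift $u_i$ loses the summand $\lambda f'(x_i)/N$ and $\tu_i$ gains it. This gives the jump.
\end{proof}

For a density $\rho\in C_c^\infty(\R)$ we have $\omega_\rho=(g\HH\rho-\HH(g\rho))'$ and $T_g(\rho)=\int\omega_\rho\,\rho\,\HH\rho$. The antisymmetry of $\HH$ and the classical identity $2\HH(\rho\HH\rho)=(\HH\rho)^2-\pi^2\rho^2$ give
$$T_g(\rho)=\int g'\rho\Big((\HH\rho)^2-\frac{\pi^2}3\rho^2\Big).$$
Up to an additive constant, the variational derivative of $T_g$ is therefore
\begin{equation}\label{DT}
DT_g(\rho)=g'(\HH\rho)^2-2\HH(g'\rho\,\HH\rho)-\pi^2g'\rho^2 .
\end{equation}
By mollification, (\ref{DT}) holds for every compactly supported density that is smooth near $\supp g$.

\subsection{An exponential form of the static equation}
\begin{lem}\label{ExpLoop}
Let $\varphi\in C^1(\R)$ and $\Lambda=\|\varphi\|_\infty+\|\varphi'\|_\infty$. Put $X=N^{-1}\la\varphi(x),2r+u+\tu\ra$. If $C\Lambda/N\le\lambda\le\Lambda$, then $\PP(|X|>\lambda)\le2\exp(-cN^2\lambda^2/\Lambda^2)$.
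\end{lem}
\begin{proof}
The density of $x(t)$ is $\Delta^{2\theta}$ times a Gaussian weight times a log-convex function. For $|\alpha|\Lambda\le1/2$, the map $x\mapsto x+\alpha\varphi(x)$ is a diffeomorphism of $\W$. Change variables by this map. Bound the log-convex factor from below by its tangent, and expand the other factors to second order. This gives
$$1\ge\E\exp\big(\alpha N^2X-CN^2\alpha^2\Lambda^2-CN|\alpha|\Lambda\big).$$
Now apply Markov's inequality with $\alpha=\pm c\lambda/\Lambda^2$.
\end{proof}

\section{Central limit theorem: Part I}\label{S5}

\subsection{The limiting covariance}
On $\D$ we define
$$U=V-\theta\HH\rho,\qquad\tilde U=-V-\theta\HH\rho .$$
These functions are smooth in $x$, and their $x$-derivatives are continuous in $(t,x)$. Let $F$ be as in Section \ref{S4.1}. For an expression $O$ that may involve $u$ and $\tu$, we write $\delta O=\frac d{d\lambda}\E_\lambda O\big|_{\lambda=0}$. We isolate the one estimate that is still missing. It is proved in Section \ref{S6}.

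\begin{fact}\label{Fact}
Every point of $\D$ has a neighborhood $I\times I'\subset\D$ such that, for all $g\in C_c^\infty(I')$,
$$\lim_{N\to\infty}\int_I\Big|\,\delta\sum_ig'(x_i)\big(u_i-U(t,x_i)\big)\big(\tu_i-\tilde U(t,x_i)\big)\Big|\,dt=0 .$$
\end{fact}

\begin{prop}\label{CovLim}
Let $s,t\in(0,1)$, and let $f',g'$ be continuous with polynomial growth. Then
$$\lim_{N\to\infty}\Cov\Big(\sum_if(x_i(s)),\sum_ig(x_i(t))\Big)=\frac1{\pi\theta}\iint\mathsf G(s,y;t,x)f'(y)g'(x)\,dy\,dx .$$
\end{prop}
\begin{proof}
By (\ref{conc}) and Lemma \ref{Apriori}, it is enough to treat smooth $f'$ and $g'$ that are compactly supported in the slices of $\D$ at times $s$ and $t$. Indeed, such functions are dense in $L^2(\rho(s,y)dy)$ and $L^2(\rho(t,x)dx)$. Once the claim is known for them, (\ref{conc}) and $\mathsf G\ge0$ show that the right side is an absolutely convergent, bounded bilinear form on these spaces.

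\step1 In this step we extract a limit. Define signed measures $c_N(t)$ by
$$\la c_N(t),\varphi\ra=N^{-1}\E\sum_i\varphi(x_i(t))\eta_i(t).$$
By (\ref{cov}), the covariance in the statement equals $\la c_N(t),g'\ra$. By Proposition \ref{Tangent} and Lemma \ref{Apriori}, we have $|c_N(t)|\le Ct(1-t)\E\mu_N(t)$ with $C=\|f'\|_\infty$. The same results show that $t\mapsto\la c_N(t),\varphi\ra$ is locally H\"older, uniformly in $N$, for Lipschitz and bounded $\varphi$.

Along a subsequence, $c_N(t)$ therefore converges for every $t$ to a weakly continuous family $c(t,x)dx$ with
\begin{equation}\label{cbound}
|c(t,x)|\le\|f'\|_\infty\,t(1-t)\,\rho(t,x).
\end{equation}
Set $\varrho=-c_x$. For a regular functional $S$ with $N$-independent kernels, (\ref{cov}) and Proposition \ref{LLN} give
\begin{equation}\label{lin}
\delta\big(NS(\mu_N(t))\big)\to\la\varrho(t),DS(\rho(t))\ra .
\end{equation}
For every regular functional we have $\delta S(\mu_N)=O(N^{-1})$.

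\step2 In this step we linearize (\ref{L3}). Let $g\in C_c^\infty(I')$ and $t\in I$, with $I,I'$ as in Fact \ref{Fact}. All limits are taken in the sense of distributions in $t$. By (\ref{L2}),
\begin{equation}\label{mom}
\delta\sum_i\varphi(t,x_i)\frac{u_i-\tu_i}2\to\la c_t,\varphi\ra\qquad\text{for smooth $\varphi$ compactly supported in $x$.}
\end{equation}
We use the identity
$$u\tu=(u-U)(\tu-\tilde U)-\theta\,\HH\rho\,(u+\tu)-V(u-\tu)+V^2-\theta^2(\HH\rho)^2 .$$
Multiply it by $g'(x_i)$, sum over $i$ and apply $\delta$. The first term is negligible by Fact \ref{Fact}. Put $\psi=g'\HH\rho$. By (\ref{L1}) and (\ref{lin}), the second term converges to
$$2\theta^2\Big\la\varrho,\int\psi[\cdot,y]\rho(y)dy\Big\ra=2\theta^2\la\varrho,\psi\HH\rho-\HH(\psi\rho)\ra .$$
The remaining terms are handled by (\ref{mom}) and (\ref{lin}). Altogether,
$$\delta\sum_ig'(x_i)u_i\tu_i\to\theta^2\la\varrho,g'(\HH\rho)^2-2\HH(\psi\rho)\ra-2\la c_t,g'V\ra+\la\varrho,g'V^2\ra .$$
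We insert this and (\ref{DT}) into (\ref{L3}). The nonlocal terms cancel. Taking the jump at $s$ into account, we find
$$\partial_t\la c_t,g\ra=2\la c_t,g'V\ra-\la\varrho,g'|\ff|^2\ra-\delta_s(t)\int gf'\rho\,dx .$$
Equivalently, in the sense of distributions on $\D$,
\begin{equation}\label{PDE}
c_{tt}+\partial_x\big(2Vc_t+|\ff|^2c_x\big)=-\rho f'\delta_s(t).
\end{equation}

\step3 In this step we solve (\ref{PDE}). Equation (\ref{Burgers}) says that $\rho_t+(\rho V)_x=0$ and $V_t+VV_x=\pi^2\theta^2\rho\rho_x$. These imply
$$\rho\big[(1/\rho)_t+(V/\rho)_x\big]=2V_x,\qquad\rho\big[(V/\rho)_t+(|\ff|^2/\rho)_x\big]=(|\ff|^2)_x .$$
Hence the left side of (\ref{PDE}) equals $\pi\theta\rho\,\mathcal Lc$, and so $-\mathcal Lc=(\pi\theta)^{-1}f'\delta_s$.

Let $\D_n$ be an exhaustion of $\D$ by smooth, relatively compact open sets containing the support of the source. Let $c^n$ be the Green potential of the source in $\D_n$. By elliptic regularity, $c-c^n$ is $\mathcal L$-harmonic in $\D_n$ and continuous up to $\partial\D_n$. Thus $|c-c^n|\le\sup_{\partial\D_n}|c|$.

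The set $\D$ is bounded, and $t(1-t)\rho$ extends continuously by $0$ to all of $\partial\D$. By (\ref{cbound}) the supremum tends to $0$. Therefore $c=(\pi\theta)^{-1}\int\mathsf G(s,y;\cdot)f'(y)dy$. This does not depend on the subsequence, which completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}
Let $F=\sum_i\int f(t,x_i(t))\kappa(dt)$, where $\partial_xf=\phi$ and $f(t,0)=0$. The variable (\ref{pairing}) is $\sqrt{\pi\theta}(F-\E F)$. Its variance converges by Proposition \ref{CovLim}, (\ref{conc}) and dominated convergence. By (\ref{conc}) and Lemma \ref{Apriori} we may assume that $\phi$ is bounded.

Consider the continuous martingale $M_t=\E[F\mid\mathcal F_t]$. By (\ref{CO}) it satisfies $d\la M\ra_t\le C\,dt$. It suffices to show that $\la M\ra_1$ converges in probability to a constant. The martingale central limit theorem then applies, and the bound on $\la M\ra$ gives convergence of all moments.

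Fix $t\in(0,1)$. Given $\mathcal F_t$, the process on $[t,1]$ is, up to Brownian scaling, the Dyson bridge from $x(t)$ to $b$. By Proposition \ref{LLN} and Lemma \ref{Apriori}, these boundary data satisfy Assumption 1 in probability, with a deterministic limit. Apply Proposition \ref{CovLim} to them along almost surely convergent subsequences. We find that
$$\E[\la M\ra_1-\la M\ra_t\mid\mathcal F_t]=\Var(F\mid\mathcal F_t)$$
converges in $L^1$ to a constant $\sigma^2(t)$.

Now let $t_k=k/n$ and $d_k=\la M\ra_{t_{k+1}}-\la M\ra_{t_k}$. Then $\E[d_k\mid\mathcal F_{t_k}]\to\sigma^2(t_k)-\sigma^2(t_{k+1})$ in $L^1$, where $\sigma^2(0)=\lim\Var F$ and $\sigma^2(1)=0$. The variables $d_k-\E[d_k\mid\mathcal F_{t_k}]$ are orthogonal and bounded by $C/n$. Hence
$$\limsup_{N\to\infty}\E|\la M\ra_1-\sigma^2(0)|\le Cn^{-1/2}.$$
Since $n$ is arbitrary, the theorem follows.\qed

\section{Central limit theorem: Part II}\label{S6}

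In this section we prove Fact \ref{Fact}. Fix $(t_0,x_0)\in\D$, and let $P(\tau)$ be the closed square with this center and half-side $\tau$. Choose $\tau_0$ with $P(3\tau_0)\subset\D$. We abbreviate $w=u+\tu$ and $G_N(z)=\int(z-y)^{-1}\mu_N(t)(dy)$.

\subsection{Convergence of the drifts}
We shall use an elementary observation twice. Suppose that $\xi_i+Cx_i$ is ordered as $x_i$, and let $\Xi$ be continuous. Suppose also that $N^{-1}\sum_i\varphi(x_i)\xi_i$ is close to $\int\varphi\,\Xi\rho$, and $\int\varphi\,d\mu_N$ is close to $\int\varphi\rho$, for a sufficiently fine finite family of bump functions $\varphi$. Since $\rho>0$ on $P(3\tau_0)$, it follows that $|\xi_i-\Xi(x_i)|$ is uniformly small for $|x_i-x_0|\le2\tau_0$.

\begin{lem}\label{Uconv}
Let $|t-t_0|\le\tau_0$. Then $\max|u_i-U(t,x_i)|\to0$ in probability, where the maximum is over $|x_i-x_0|\le2\tau_0$. The same holds for $\tu$ and $\tilde U$.
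\end{lem}
\begin{proof}
Let $\varphi$ be a bump function as above and put $j(t)=N^{-1}\sum_i\varphi(x_i)u_i$. Apply It\^o's formula to a primitive of $\varphi$. By (\ref{symm}), Proposition \ref{LLN} and $\rho_t+(\rho V)_x=0$,
$$\int_t^{t+\gamma}j(t')\,dt'\to\int_t^{t+\gamma}\!\!\int\varphi\,U\rho\,dx\,dt'\qquad\text{in }L^1.$$
The drift of $Nj$ was computed in the proof of Proposition \ref{Loop}. We have $N^{-1}\tr Q^\circ\le N^{-1}\tr A=|r|^2/\theta$. By (\ref{cancel}) and Lemma \ref{Apriori}, the drift of $j$ is therefore bounded in $L^1$.

It follows that $j(t)$ is within $C\gamma$ of $\E[\gamma^{-1}\int_t^{t+\gamma}j\mid\mathcal F_t]$ in $L^1$. Hence $j(t)\to\int\varphi\,U\rho$, and the observation applies by Lemma \ref{Struct}(a).
\end{proof}

\subsection{Self-improving estimates for the drifts}\label{S6.2}
Let $\mathcal E_t(\tau,L,\varepsilon)$ be the event that
$$\max(|u_{ij}|,|\tu_{ij}|)\le L|x_{ij}|+\varepsilon\qquad\text{for all $i$ with $|x_i(t)-x_0|\le\tau$ and all $j$.}$$
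We always take $L\ge\max(t^{-1},(1-t)^{-1})$ on $P(3\tau_0)$. By Lemma \ref{Struct}(a), only upper bounds on $u_{ij}$ and $\tu_{ij}$ for $i<j$ then need proof.

\begin{prop}\label{Lip}
There is $L$ such that $\PP\big(\mathcal E_t(\tau_0/2,L,N^{-3/5})\big)\ge1-N^{-100}$ for all large $N$ and all $|t-t_0|\le\tau_0/2$.
\end{prop}
\begin{proof}
We split the proof into four steps.

\step1 In this step we obtain a weak initial estimate. Let $d_0$ and $\varepsilon_0\le d_0^2/2$ be small constants. Let $\mathcal A_t$ be the event on which the following three bounds hold:
\begin{enumerate}
\item[(i)] $|w_i+2\theta\HH\rho(t,x_i)|\le\varepsilon_0$ whenever $|x_i-x_0|\le2\tau_0$;
\item[(ii)] $|G_N(z)-\int(z-y)^{-1}\rho(t,y)dy|\le\varepsilon_0$ for $|\Re z-x_0|\le\tau_0$ and $\Im z=d_0$;
\item[(iii)] $|\theta G_N(z)^2+N^{-1}\sum_jw_j/(z-x_j)|\le\varepsilon_0$ for $|\Re z-x_0|\le\tau_0$ and $N^{-3/10}\le\Im z\le1$.
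\end{enumerate}
We claim that $\PP(\mathcal A_t^c)\le p_0:=\exp(-N^{1/2})$ for large $N$, uniformly in $|t-t_0|\le\tau_0$.

Bound (ii) follows from (\ref{conc}) and Proposition \ref{LLN}. For (i) we use in addition Lemma \ref{ExpLoop}, (\ref{symm}) and the observation above. For (iii), apply Lemma \ref{ExpLoop} to the real and imaginary parts of $(z-\cdot)^{-1}$, for which $\Lambda\le2N^{3/5}$. Then take a union bound over a net of polynomial size; the expression in (iii) is $CN$-Lipschitz in $z$.

For $i<j$, Lemma \ref{Struct}(a) gives $u_{ij}\le w_{ij}+Cx_{ij}$ and $u_{ij}\le C$. The same holds for $\tu$. Hence (i) implies $\mathcal E_t(\tau_0,L_0,2\varepsilon_0)$, where $L_0$ does not depend on $d_0$ or $\varepsilon_0$.

\step2 In this step we bound the density from below on a small scale. Let $\tau\le\tau_0$, $L\le L_0+1$ and $N^{-3/5}\le\varepsilon\le2\varepsilon_0$, and put $d=\varepsilon^{1/2}$. We claim that if $d_0$ and then $\varepsilon_0$ are chosen small, then on $\mathcal A_t\cap\mathcal E_t(\tau,L,\varepsilon)$
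\begin{equation}\label{dens}
|\Im G_N(x_i+\ii d)|\ge\rho_*:=\min_{P(3\tau_0)}\rho\qquad\text{whenever }|x_i-x_0|\le\tau .
\end{equation}
By (iii), we have
$$(2\theta G_N(z)+w_i)^2=w_i^2-4\theta D(z)+O(\varepsilon_0),\qquad D(z)=\frac1N\sum_j\frac{w_{ji}}{z-x_j}.$$
Take $z=x_i+\ii d$ and $z_0=x_i+\ii d_0$. By the Cauchy--Schwarz inequality and (ii),
$$|D(z)-D(z_0)|\le\frac1N\sum_j\frac{2(L|x_{ij}|+\varepsilon)d_0}{|z-x_j||z_0-x_j|}\le2L\big(d_0|\Im G_N(z_0)|\big)^{1/2}+\frac{2\varepsilon}d\le C\sqrt{d_0}.$$
So $(2\theta G_N(z)+w_i)^2$ is close to $(2\theta G_N(z_0)+w_i)^2$. By (i) and (ii), the latter is close to $-(2\pi\theta\rho(t,x_i))^2$. Since $w_i$ is real, $|\Im G_N(z)|$ is close to $\pi\rho(t,x_i)$. This proves (\ref{dens}).

\step3 This is the self-improvement step. Keep $\tau,L,\varepsilon$ as in Step 2 and put
$$\gamma=\varepsilon^{1/20},\qquad \tau'=\tau-4\gamma,\qquad L'=L+\gamma,\qquad\varepsilon'=\varepsilon^{5/4}.$$
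Suppose that $\PP(\mathcal E_t(\tau,L,\varepsilon)^c)\le p$ for all $|t-t_0|\le\tau$, where $p\ge p_0$. We claim that
\begin{equation}\label{improve}
\PP\big(\mathcal E_t(\tau',L',\varepsilon')^c\big)\le N^C\sqrt p\qquad\text{for all }|t-t_0|\le\tau'.
\end{equation}

Choose a smooth function $\psi(t,x)$ with values in $[0,\varepsilon]$ that equals $0$ on $P(\tau-3\gamma)$ and $\varepsilon$ outside $P(\tau-2\gamma)$. Its first and second derivatives can be taken to be $O(\varepsilon\gamma^{-2})$. Choose a smooth $\Theta\ge0$ that equals $0$ on $P(\tau-\gamma)$ and equals $2R/(1-t_0-\tau_0)$ outside the interior of $P(\tau)$. Write $\psi_i=\psi(t,x_i)$ and $\Theta_i=\Theta(t,x_i)$, and define
$$y=u-L'x,\qquad y^\pm_i=y_i\pm\psi_i,\qquad Y_{ij}=y_i^--y_j^+,\qquad m(t)=\max_{i<j}\,(Y_{ij}-\Theta_i-\Theta_j).$$
By Lemma \ref{Struct}(a), $y_{ij}\le2R/(1-t)$ for $i<j$. Hence $m(t_0+\tau)\le0$.

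Suppose that $\mathcal A_t\cap\mathcal E_t(\tau,L,\varepsilon)$ holds and that $m(t)\ge\varepsilon'/2$ is attained at $(i,j)$. Because of $\Theta$, both particles lie in $P(\tau)$, and so $y_{ij}\le\varepsilon-\gamma x_{ij}$. This forces $x_{ij}\le\varepsilon/\gamma\le d$ and $\psi_i,\psi_j<\varepsilon$. Thus both particles lie in $P(\tau-2\gamma)$, the function $\Theta$ vanishes near them, and $m=Y_{ij}$.

We also have
\begin{equation}\label{maxpair}
y_k^-\le y_i^-\quad\text{for }k<j,\qquad\qquad y_k^+\ge y_j^+\quad\text{for }k>i .
\end{equation}
If $\Theta_k=0$, this is the maximality of $(i,j)$. Otherwise $\psi_k=\varepsilon$, and $\mathcal E_t(\tau,L,\varepsilon)$ shows that $Y_{kj}\le0$, respectively $Y_{ik}\le0$.

Since $\G u=Au$ and $Ax=r$, the drift of $y$ is $Ay-L'u$. By (\ref{cancel}), the drift of $\psi_i$ is $(A\psi)_i+O(\varepsilon\gamma^{-2})$. Also $|u_{ij}|\le C\varepsilon/\gamma$. So the drift of $Y_{ij}$ equals
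$$(Ay^-)_i-(Ay^+)_j+O(\varepsilon\gamma^{-2}).$$
Up to the factor $\theta/N$, a particle $k\ne i,j$ contributes
$$\frac{y_i^--y_k^-}{x_{ik}^2}+\frac{y_k^+-y_j^+}{x_{jk}^2}.$$
The two numerators add up to $Y_{ij}+2\psi_k\ge Y_{ij}$. By (\ref{maxpair}), the numerator over the smaller denominator is non-negative. Hence the contribution is at least $Y_{ij}/(|x_{ik}|+d)^2$. The single terms coming from $k=i$ and $k=j$ obey the same bound.

By (\ref{dens}), the drift of $Y_{ij}$ is therefore at least
$$\frac{\theta Y_{ij}}{2d}\,|\Im G_N(x_i+\ii d)|-C\varepsilon\gamma^{-2}\ge c\,\varepsilon^{3/4}-C\varepsilon^{9/10}.$$
This is positive if $\varepsilon_0$ is small.

Off the event $\mathcal A_t\cap\mathcal E_t(\tau,L,\varepsilon)$ we use a crude bound. By Lemma \ref{Struct}(a) and (\ref{Menger}), the drift of every $Y_{ij}-\Theta_i-\Theta_j$ is at most $N^C(1+|r|+|u|)$ in absolute value. The martingale parts have bounded integrands.

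By Tanaka's formula, the drift of a finite maximum of continuous semimartingales is at least the drift of a maximizer. Apply this to $(m-\varepsilon'/2)_+$ on $[t,t_0+\tau]$. The Cauchy--Schwarz inequality and Lemma \ref{Apriori} give
$$\E\big(m(t)-\varepsilon'/2\big)_+\le N^C\sqrt p .$$
Since $\varepsilon'\ge N^{-1}$, we get $\PP(m(t)>\varepsilon')\le N^C\sqrt p$.

If $m(t)\le\varepsilon'$, then $u_{ij}\le L'x_{ij}+\varepsilon'$ for all $i<j$ with both particles in $P(\tau-3\gamma)$. If one particle lies in $P(\tau')$ and the other lies outside $P(\tau-3\gamma)$, then $\varepsilon\le\gamma|x_{ij}|$. In that case the required bound already follows from $\mathcal E_t(\tau,L,\varepsilon)$. Time reversal handles $\tu$, and (\ref{improve}) is proved.

\step4 Start from $(\tau_0,L_0,2\varepsilon_0)$ with $p=p_0$, and apply Step 3 until $\varepsilon<N^{-3/5}$. This takes $n=O(\log\log N)$ rounds. If $\varepsilon_0$ is small, the sum of all the numbers $\gamma$ is below $\min(1,\tau_0/8)$. The final failure probability is at most $N^C\exp(-2^{-n}N^{1/2})$, which is below $N^{-100}$ for large $N$.
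\end{proof}

From now on $L$ is as in Proposition \ref{Lip}. We let $\ee(t)\ge0$ be the least $\varepsilon$ for which $\mathcal E_t(\tau_0/2,L,\varepsilon)$ holds. By Lemma \ref{Struct}(a) we have $\ee\le C$, and so $\E\,\ee^4\le CN^{-12/5}$.

\subsection{Regularity of the tangent process}
Let $\chi$ be smooth, supported in $P(\tau_0/2)$, and equal to $1$ on $P(\tau_0/3)$. Put $\xi_i=\chi(t,x_i)\eta_i$.

\begin{prop}\label{Hhalf}
We have $\E\int\la\xi,A\xi\ra\,dt\le CN$.
\end{prop}
\begin{proof}
Let $Y=\la\xi,A\xi\ra$. Since $Y\le C\sqrt N|A\xi|$, it suffices to show that $\E\int|A\xi|^2dt\le CN$. All time integrals are taken over $|t-t_0|\le\tau_0/2$.

By It\^o's formula, $d\xi_i=\alpha_idt+N^{-1/2}\sigma_idB_i$, where $|\sigma_i|\le C$ and $|\alpha|^2\le C(|\dot\eta|^2+|r|^2+N)$. By Lemma \ref{Struct}(c), the drift of $Y$ is
\begin{equation}\label{Ydrift}
|A\xi|^2-\la\xi,\Hess\mathcal W\,\xi\ra+\la\xi,Z\xi\ra+2\la A\xi,\alpha\ra+\frac1N\sum_i\sigma_i^2A_{ii}-\frac{4\theta}{N^2}\sum_{i\ne j}\frac{\sigma_i\xi_{ij}}{x_{ij}^3}.
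\end{equation}

We estimate these terms in turn. The fifth is non-negative. By (\ref{Menger}), the sixth is at most $C|A\xi||r|$ in absolute value. From $|\xi_{ij}|\le C|\eta_{ij}|+C|x_{ij}|$ we get
$$\la\xi,\Hess\mathcal W\,\xi\ra\le C\la\eta,\Hess\mathcal W\,\eta\ra+C|r|^2 .$$
If $\xi_{ij}\ne0$, then one of the two particles lies in $P(\tau_0/2)$. Hence, by the Cauchy--Schwarz inequality and (\ref{Menger}),
$$-\la\xi,Z\xi\ra\le2LY+\frac{2\theta\ee}N\sum_{i<j}\frac{\xi_{ij}^2}{x_{ij}^3}\le2LY+C\ee|A\xi|(NY)^{1/2}\le C\sqrt N|A\xi|+C\ee N^{3/4}|A\xi|^{3/2}.$$
By Young's inequality, (\ref{Ydrift}) is at least
$$\tfrac12|A\xi|^2-C\big(|\dot\eta|^2+\la\eta,\Hess\mathcal W\,\eta\ra+|r|^2+N+\ee^4N^3\big).$$
The process $Y$ vanishes at both ends of the time interval. The claim thus follows from (\ref{energy}), Lemma \ref{Apriori} and the bound on $\E\,\ee^4$, provided that the local martingale part $M$ of $Y$ has mean zero.

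To check this, fix $N$. The vector $A\eta=v-\dot\eta+Q\eta$ is square integrable by (\ref{energy}). By (\ref{Menger}) and Lemma \ref{Apriori}, the sum $\Sigma=\sum_{i<j}\xi_{ij}^2x_{ij}^{-4}$ then satisfies $\E\int\Sigma\,dt<\infty$. Since $|A\xi|^2\le C_N\Sigma$, the drift (\ref{Ydrift}) is integrable.

The Cauchy--Schwarz inequality gives $d\la M\ra\le C_N(1+Y)\Sigma\,dt$. After localization, the Burkholder--Davis--Gundy inequality yields $\E\sup Y\le C_N+C_N(1+\E\sup Y)^{1/2}$. Hence $\sup Y$ and $\sup|M|$ are integrable, and $M$ is a martingale.
\end{proof}

\subsection{Proof of Fact \ref{Fact}}
We take $I\times I'$ to be the interior of $P(\tau_0/4)$. For $t\in I$ put
$$\varphi_i=g'(x_i)\big(u_i-U(t,x_i)\big),\qquad\tilde\varphi_i=g'(x_i)\big(\tu_i-\tilde U(t,x_i)\big).$$
These vectors are bounded. By Lemma \ref{Uconv}, the variable $\epsilon_N=\|\varphi\|_\infty+\|\tilde\varphi\|_\infty$ tends to $0$ in probability.

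Let $\Gamma$ be the sum in Fact \ref{Fact}. The $\lambda$-derivative of $u$ at $\lambda=0$ is $v/N$, and $|v_i|\le C$. By time reversal the same holds for $\tu$. Hence $\delta\Gamma=\Cov(F,\Gamma)+o(1)$. By (\ref{cov}) and Lemma \ref{Uconv},
$$\delta\Gamma=N^{-1}\E\big[\la\tilde\varphi,Q\eta\ra+\la\varphi,\tilde Q\eta\ra\big]+o(1),\qquad\tilde Q=\nabla\tu .$$
The errors are bounded and tend to $0$ for each $t$. We treat the first term. The second is treated in the same way, because Lemma \ref{Struct}(b) also holds for $\tilde Q+t^{-1}$. We may replace $Q$ by $Q^\circ$, and we split $\eta=\xi+(\eta-\xi)$.

Choose a smooth function $\zeta(x)$ that equals $1$ on $I'$ and $0$ for $|x-x_0|\ge\tau_0/3$. Only entries $Q_{ik}$ with $\zeta(x_i)=1$ and $\zeta(x_k)=0$ enter $\la\tilde\varphi,Q^\circ(\eta-\xi)\ra$. Both $A$ and $A-Q^\circ$ are graph Laplacians. So the sum of $|Q_{ik}|$ over these pairs is at most
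$$\la\zeta(x),A\zeta(x)\ra+\la\zeta(x),(A-Q^\circ)\zeta(x)\ra\le2\la\zeta(x),A\zeta(x)\ra\le CN .$$
Therefore $|\la\tilde\varphi,Q^\circ(\eta-\xi)\ra|\le CN\epsilon_N$.

Next, $0\le Q^\circ\le A$ gives
$$|\la\tilde\varphi,Q^\circ\xi\ra|\le\la\tilde\varphi,A\tilde\varphi\ra^{1/2}\la\xi,A\xi\ra^{1/2}.$$
By Proposition \ref{Hhalf}, it remains to show that $N^{-1}\E\int_I\la\tilde\varphi,A\tilde\varphi\ra\,dt\to0$.

We have $|\tilde\varphi_{ij}|\le\min(2\epsilon_N,\,C|x_{ij}|+C\ee)$. On the event $\ee\le N^{-3/5}$, this and (\ref{Menger}) give
$$\frac1N\la\tilde\varphi,A\tilde\varphi\ra\le C\iint\min\Big(1,\frac{\epsilon_N^2}{|x-y|^2}\Big)d\mu_Nd\mu_N+CN^{-6/5}|r|^2 .$$
The first term is bounded, and it tends to $0$ in probability because $\rho(t,x)dx$ has no atoms. The second has expectation $O(N^{-1/5})$.

On the complementary event, which has probability at most $N^{-100}$, Lemma \ref{Struct}(a) bounds the left side by $CN^4$. Dominated convergence in $t$ finishes the proof of Fact \ref{Fact}, and with it the proof of Theorem \ref{Main}.\qed

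\section{Application to the HCIZ measure}\label{S7}

In this section we prove Corollary \ref{CorHCIZ}. Fix $t$ and $n\ge\deg p$. Let $m_k=N^{-1}\tr\mathbf D_t^k$ for $k\le n$; these variables are bounded. By Wick's formula applied to (\ref{Xt}),
$$\E[\tr\mathbf X_t^k\mid\mathbf U]=N\big(m_k+P_k(m_1,\dots,m_{k-1})\big)+O(N^{-1})$$
for fixed polynomials $P_k$.

The left side has bounded variance by Theorem \ref{Main}. After division by $N$ it converges to a constant by Proposition \ref{LLN}. Induction on $k$ shows that $\Var(Nm_k)$ is bounded and that $m_k$ converges to a constant.

We may therefore linearize the polynomials $P_k$. Up to an error that tends to $0$ in probability, the vector $(N(m_k-\E m_k))_{k\le n}$ is a fixed linear image of
$$Y'=\big(\E[\tr\mathbf X_t^k\mid\mathbf U]-\E\tr\mathbf X_t^k\big)_{k\le n}.$$

Let $Y''=(\tr\mathbf X_t^k-\E[\tr\mathbf X_t^k\mid\mathbf U])_{k\le n}$. Given $\mathbf U$, we apply the central limit theorem for a GUE matrix shifted by a bounded deterministic matrix \cite{CD,Gu02}. It shows that $Y''$ is asymptotically a centered Gaussian vector, whose covariance $\Sigma''$ depends only on the limits of the moments of $\mathbf D_t$.

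By Theorem \ref{Main}, $Y'+Y''$ is asymptotically a centered Gaussian vector with some covariance $\Sigma$. Conditioning on $\mathbf U$ in the characteristic function shows that $Y'$ converges to a centered Gaussian vector with covariance $\Sigma-\Sigma''$. The corollary follows.\qed

\end{document}
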